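# Symplectic plane curves with large Alexander polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a root $\zeta\ne1$ of the Alexander polynomial of a symplectic plane curve with simple singularities has multiplicity at most $22$, whatever the degree of the curve. For all but twelve orders of $\zeta\neq\pm1$, the largest possible multiplicity is exactly $3$. The proof is topological: it compares the cup product on one cyclic covering with the signature of another.

## 1. Introduction

### 1.1. Symplectic curves and Alexander polynomials

Let $\omega$ be the Fubini–Study form on $\mathbb P^2$. A *symplectic curve* is a closed subset $B\subset\mathbb P^2$ that is an embedded symplectic surface away from finitely many singular points. Each singular point $P$ is required to have a smooth chart, with complex structure tamed by $\omega$, in which $B$ is a reduced holomorphic curve $f_P=0$ (cf. [GS]). The curve may be reducible. Its degree $d>0$ is given by its homology class. Reduced algebraic curves are symplectic. So are Hurwitz curves with holomorphic singularities, after a rescaling along the fibers of their pencil [AK].

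Sending each meridian of $B$ to $1\in\mathbb Z_d$ defines a cyclic covering $U\to\mathbb P^2\smallsetminus B$. The *Alexander polynomial* $\Delta_B(t)$ is the characteristic polynomial of the deck translation on $H^1(U;\mathbb C)$. We write $s(\zeta)$ for the multiplicity of $\zeta$ as its root. If $B$ is irreducible and $\pi=\pi_1(\mathbb P^2\smallsetminus B)$, then $\deg\Delta_B$ is the rank of $\pi'/\pi''$.

An irreducible algebraic curve with only nodes and ordinary cusps has $\Delta_B=(t^2-t+1)^s$, see [L1], and Libgober [L2] asked how large $s$ can be. For irreducible sextics with simple singularities, the answer is governed by Degtyarev's *weight* $w(B)$. This is the sum over the singular points of $w(\mathbf A_{3k-1})=k$ and $w(\mathbf E_6)=2$, the other types having weight zero. The values $s=1,2,3$ first occur at weights $6,8,9$, see [O], [D]. Cogolludo-Agustín and Libgober [CL] found a cuspidal curve with $s=4$. The upper bounds in [CL] and [Kl] are linear in $d$ and rely on algebraic geometry.

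Symplectic curves are much more flexible. Moishezon [M] constructed infinitely many cuspidal Hurwitz curves with the same degree and singularities and with distinct fundamental groups. Kulikov [Ku], continuing [GK], showed that every product of cyclotomic polynomials taking value $1$ at $t=1$ is the Alexander polynomial of an irreducible Hurwitz curve, with no restriction on its singularities. Awada and Golla [AG] extended Libgober's divisibility theorems to symplectic curves, but these allow $s(\zeta)$ to grow with $d$. We show that no such growth occurs when the singularities are simple.

### 1.2. Principal results

A singular point $P$ is called *$\zeta$-resonant* if $\zeta$ is an eigenvalue of the monodromy of $f_P$. Only these points need to be simple.

**Theorem 1.1.** *Let $B$ be a symplectic curve and let $\zeta\ne1$ be a root of unity. Assume that all $\zeta$-resonant singular points of $B$ are simple. If $\zeta=-1$, then $s(\zeta)=0$. Otherwise, let $n\ge3$ be the order of $-\zeta$. Then*
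$$s(\zeta)+1<\frac{4n(n-1)}{(n-2)^2}.$$

Explicitly, the bounds are as follows.

| $n$ | 3 | 4 | 5 | 6 | 7, 8 | 9, …, 14 | $\ge15$ |
|---|---|---|---|---|---|---|---|
| $s(\zeta)\le$ | 22 | 10 | 7 | 6 | 5 | 4 | 3 |

**Theorem 1.2.** *If $-\zeta$ has order at least $15$, the maximum of $s(\zeta)$ over all symplectic curves with simple singularities equals $3$. It is attained by an algebraic curve.*

**Corollary 1.3.** *A symplectic curve whose singularities are nodes and ordinary cusps has Alexander polynomial $(t-1)^a(t^2-t+1)^s$ with $s\le22$.*

Theorems 1.1 and 1.2 are proved in 4.3 and 5.1, respectively. We do not determine the exact maxima for $3\le n\le14$.

The main step is an extension of the thresholds $6,8,9$ to all degrees and all roots. A simple singularity has a weighted homogeneous equation. If the coordinates have coprime weights $a,b$ and the equation has degree $c$, put $e(P)=c^2/ab$. The *$\zeta$-weight* $e_\zeta(B)$ is the sum of $e(P)$ over the $\zeta$-resonant points of $B$.

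**Theorem 1.4.** *Under the hypotheses of Theorem 1.1, with $s=s(\zeta)$, one has*
$$e_\zeta(B)\ \ge\ \frac{2s}{s+1}\,d^2 .$$

Theorem 1.4 is proved in 3.3. For a primitive sixth root of unity, it reads
$$w(B)\ge\frac{s}{s+1}\cdot\frac{d^2}{3}.\tag{1.1}$$
For $d=6$ and $s=1,2,3$, the right hand side is $6,8,9$.

### 1.3. Related ideas

Theorem 1.4 comes from a quadratic and a quartic identity for the restrictions of a cohomology class to the singular points. They have the same shape as the abelian anomaly cancellation equations of six-dimensional supergravity, which are used to constrain abelian gauge groups and Mordell–Weil groups [PT], [MP]. Here they follow from the anticommutativity of the cup product. The averaging applied to them is familiar from Welch's bound [W] and the theory of projective designs.

The upper bound on the weight uses Rokhlin's signature formula [R]. It is a topological form of Varchenko's spectral bound [V]; cf. Borodzik and Némethi [BN].

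### 1.4. Contents of the paper

In §2, we introduce the coverings and collect the local data. In §3, we bound the $\zeta$-weight from below. In §4, we bound it from above and compare the two estimates. Extremal curves and consequences are discussed in §5.

## 2. The coverings

In this section, we show that the eigenspace computing $s(\zeta)$ is detected at the resonant points, each simple resonant point contributing one linear form.

### 2.1. Conventions

Homology and cohomology have complex coefficients. A subscript $\zeta$ denotes an eigenspace of the deck translation. We assume that $\zeta\ne1$ and $\zeta^d=1$; if $\zeta^d\neq1$, then $s(\zeta)=0$. We abbreviate $s=s(\zeta)$.

Both $s$ and the set of resonant points are invariant under the Galois conjugation of $\zeta$. Hence, for $\zeta\neq-1$, we can assume that
$$\zeta=e^{2\pi i\alpha},\qquad \alpha=\tfrac12-\tfrac1n,\qquad n\ge3. \tag{2.1}$$
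Intersection forms of $4$-manifolds are extended to Hermitian forms. The eigenspaces for $\zeta$ and $\bar\zeta$ have the same dimension and inertia indices, so we need not distinguish between them when counting.

### 2.2. Smoothing

Choose disjoint Milnor balls $D_P$ about the singular points. To *smooth* $P$, replace $B\cap D_P$ with $\{f_P=\varepsilon\rho\}$, where $\rho$ is a cut-off function equal to $1$ on a smaller Milnor ball. For small $\varepsilon\ne0$, the new surface is holomorphic in the smaller ball and $C^1$-close to $B$ outside it. Thus, the result is a symplectic curve.

Let $B'$ be obtained by smoothing all singular points. It is connected, since any two components would have positive degrees and hence intersect. By adjunction, $\chi(B')=3d-d^2$.

The normalization of $B$ has at most $d$ components, and its Euler characteristic is $\chi(B')+2\sum\delta(P)$. Hence, the number $r$ of singular points of $B$ satisfies
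$$r\le\sum\delta(P)\le\tfrac12d(d-1).\tag{2.2}$$

Let $X'\to\mathbb P^2$ be the $d$-fold cyclic covering ramified at $B'$. Then
$$X'=W\cup\bigsqcup_P M_P,$$
where $W$ lies over the complement of the open balls and $M_P$ is the Milnor fiber of the singularity $z^d=f_P(x,y)$. Each $M_P$ has the homotopy type of a bouquet of $2$-spheres. Put $\Sigma_P=\partial M_P$ and
$$V=H^1(W)_\zeta.$$

Removing the ramification locus from $W$, $X'$, or $\Sigma_P$ does not change the $\zeta$-part of the cohomology. Indeed, by the Thom isomorphism, the deck translation acts trivially on the relative cohomology. Since $W$ without its ramification locus is homotopy equivalent to $U$, we have $\dim V=s$. Similarly, the Wang sequence of the Milnor fibration of $f_P$ shows that $H^1(\Sigma_P)_\zeta\neq0$ if and only if $P$ is resonant.

### 2.3. Restriction to the links

Apart from adjunction, we need one fact from symplectic topology.

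**Theorem 2.1** (Awada, Golla [AG]). *The Alexander polynomial of a nonsingular symplectic curve in $\mathbb P^2$ has no roots other than $1$.*

This is the nonsingular case of their divisibility theorem. They also remove a generic line, which does not affect our use of the result, since the affine group surjects onto the projective one. Theorem 2.1 also follows from the recent theorem that every nonsingular symplectic curve in $\mathbb P^2$ is isotopic to an algebraic one; see [LLS, Theorem 7.1] and the work of Gu cited there. For algebraic curves, the statement is classical.

**Lemma 2.2.** *The restriction $V\to\bigoplus_PH^1(\Sigma_P)_\zeta$ is injective. Smoothing a point that is not resonant does not change $s$.*

*Proof.* Since $H^1(M_P)=0$, the Mayer–Vietoris sequence gives an exact sequence
$$H^1(X')_\zeta\longrightarrow V\longrightarrow\bigoplus_PH^1(\Sigma_P)_\zeta .$$
Its first term vanishes by Theorem 2.1 applied to $B'$.

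If $P$ is not resonant, then $H^0(\Sigma_P)_\zeta=H^1(\Sigma_P)_\zeta=0$. Hence, the Mayer–Vietoris sequence gives $H^1(W\cup M_P)_\zeta\cong V$. ∎

Smoothing the non-resonant points does not change $e_\zeta(B)$ either. Therefore, *until the end of §4, we assume that all singular points of $B$ are resonant and simple.*

### 2.4. Simple singularities

Table 1 lists the equations of the simple singularities, the numbers $e(P)$, and the Coxeter number $h$ and the exponents of the corresponding root systems.

**Table 1.** Simple singularities

| Type | $f_P$ | $e(P)$ | $h$ | Exponents |
|---|---|---|---|---|
| $\mathbf A_k$ | $x^2+y^{k+1}$ | $2k+2$ | $k+1$ | $1,2,\dots,k$ |
| $\mathbf D_k$, $k\ge4$ | $x^2y+y^{k-1}$ | $\frac{2(k-1)^2}{k-2}$ | $2k-2$ | $1,3,\dots,2k-3$ and $k-1$ |
| $\mathbf E_6$ | $x^3+y^4$ | $12$ | $12$ | $1,4,5,7,8,11$ |
| $\mathbf E_7$ | $x^3+xy^3$ | $27/2$ | $18$ | $1,5,7,9,11,13,17$ |
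| $\mathbf E_8$ | $x^3+y^5$ | $15$ | $30$ | $1,7,11,13,17,19,23,29$ |

The spectral numbers of $f_P$, normalized to lie in $(0,2)$, are $\gamma_j=\frac12+\frac jh$, where $j$ runs over the exponents. The eigenvalues of the monodromy are $e^{2\pi i\gamma_j}$. None of them is $-1$, so Lemma 2.2 proves Theorems 1.1 and 1.4 for $\zeta=-1$. From now on, $\zeta$ is as in (2.1).

**Lemma 2.3.** *The numbers of positive, zero, and negative squares of the intersection form on $H_2(M_P)_\zeta$ are the numbers of exponents $j$ with $j<h/n$, $j=h/n$, and $j>h/n$, respectively. A simple point $P$ is resonant if and only if $h/n$ is an exponent, and then $\dim H^1(\Sigma_P)_\zeta=1$.*

*Proof.* We apply Steenbrink's description [S] of the intersection form of a weighted homogeneous singularity to $z^d-f_P$. The graded pieces of the mixed Hodge structure on $H^2(M_P)$ are spanned by the forms
$$\varphi_j(x,y)\,z^{k-1}\,dx\wedge dy\wedge dz,\qquad 0<k<d,$$
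where $\{\varphi_j\}$ is a monomial basis of the Milnor algebra of $f_P$. Such a form has spectral number $l=\gamma_j+k/d$. It contributes a zero square if $l$ is an integer. Otherwise, it contributes a positive square if $\lfloor l\rfloor$ is even and a negative square if $\lfloor l\rfloor$ is odd.

The deck translation multiplies the form by $e^{2\pi ik/d}$. On the $\zeta$-eigenspace we have $k/d=\alpha$, so that
$$l=1+\frac jh-\frac1n\in(0,2).$$
This proves the first statement.

The radical of $H_2(M_P)$ is $H_2(\Sigma_P)\cong H^1(\Sigma_P)$. The only exponent that can be repeated is $h/2$, whereas $h/n<h/2$. This proves the second statement. ∎

## 3. The lower bound on the weight

In this section, we fill the links $\Sigma_P$ so that all classes in $V$ extend, and we compute their cup products.

### 3.1. The weighted blow-up

At each singular point $P$, choose coordinates in which $f_P$ is as in Table 1, and take for $D_P$ a round ball. Let $a,b$ be the coprime weights of $x,y$, and let $c$ be the degree of $f_P$.

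Let $S$ be the result of the $(a,b)$-weighted blow-ups of $\mathbb P^2$ at all these points. Topologically, $D_P$ is replaced with the mapping cylinder of the Seifert fibration $\partial D_P\to E_P=\partial D_P/S^1$. The space $S$ is a closed oriented orbifold, so it satisfies Poincaré duality over $\mathbb Q$. One has $E_P^2=-1/ab$.

Put $\epsilon_P=c[E_P]$, and let $\lambda$ be the class of a line. These classes form an orthogonal basis of $H^2(S)$, and
$$\lambda^2=1,\qquad\epsilon_P^2=-e(P),\qquad[\tilde B]=d\lambda-\sum_P\epsilon_P,\tag{3.1}$$
where $\tilde B$ is the proper transform of $B$.

The circle acts on $\Sigma_P$ by $(x,y,z)\mapsto(u^{da}x,u^{db}y,u^cz)$, and this action commutes with the deck translation. The orbit space $\tilde E_P$ is a closed oriented surface, which is a finite ramified covering of $E_P$. The Seifert fibration $\Sigma_P\to\tilde E_P$ has nonzero Euler number, as does that of the link of any weighted homogeneous normal surface singularity. Hence, the Gysin sequence gives
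$$H^1(\tilde E_P)\cong H^1(\Sigma_P).\tag{3.2}$$

Let $X$ be the union of $W$ and the mapping cylinders of these fibrations. The group $\mathbb Z_d$ acts on $X$ with quotient $S$. By (3.2) and the Mayer–Vietoris sequence,
$$H^1(X)_\zeta=V.$$
Besides, the projection identifies the ring $H^*(S)$ with the invariant subring of $H^*(X)$.

### 3.2. Two identities

For $v\in V$, consider the class
$$F(v)=i\,v\cup\bar v\in H^2(X).$$
It is real. It is also invariant, since $\zeta\bar\zeta=1$. Hence, we can write
$$F(v)=q(v)\lambda-\sum_Pq_P(v)\epsilon_P,$$
where $q$ and the $q_P$ are Hermitian forms on $V$.

**Lemma 3.1.** *There are linear forms $\ell_P\colon V\to\mathbb C$, with no common nonzero zero, such that $q_P=\pm|\ell_P|^2$.*

*Proof.* By (3.1), $e(P)q_P(v)=F(v)\cdot\epsilon_P$. Thus, $q_P(v)$ is a positive constant times
$$i\,\langle v\cup\bar v,[\tilde E_P]\rangle.$$
This expression defines a nondegenerate Hermitian form on $H^1(\tilde E_P)$, for which distinct eigenspaces of the deck translation are orthogonal. By (3.2) and Lemma 2.3, the $\zeta$-eigenspace is a line, so the form is definite on it.

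Hence, we can take for $\ell_P$ the restriction $V\to H^1(\tilde E_P)_\zeta$, written in a suitable coordinate. The joint kernel of the forms $\ell_P$ is trivial by Lemma 2.2. ∎

**Proposition 3.2.** *For each $v\in V$, one has*
$$q(v)^2=\sum_Pe(P)\,q_P(v)^2,\qquad d\,q(v)=\sum_Pe(P)\,q_P(v).$$

*Proof.* Since $v$ has odd degree, $v\cup v=0$. Therefore $F(v)^2=0$, which is the first identity in view of (3.1).

The curve $\tilde B$ lifts homeomorphically to a subset $R\subset X$ that is fixed pointwise by the deck translation. Since $\zeta\ne1$, the restriction of $v$ to $R$ vanishes. Therefore $F(v)\cdot[\tilde B]=0$, which is the second identity. ∎

### 3.3. Proof of Theorem 1.4

We can assume that $s\ge1$. By Lemma 3.1 and the first identity, $q(v)\ne0$ for $v\ne0$. Since $V\smallsetminus0$ is connected, $q$ is definite. Thus, $\|v\|^2=|q(v)|$ is a Hermitian norm on $V$, and Proposition 3.2 gives
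$$\|v\|^4=\sum_Pe(P)|\ell_P(v)|^4,\qquad d\,\|v\|^2\le\sum_Pe(P)|\ell_P(v)|^2.\tag{3.3}$$

For a linear form $\ell$ on an $s$-dimensional Hermitian space, the mean values of $|\ell|^2$ and $|\ell|^4$ on the unit sphere are
$$\frac{\|\ell\|^2}{s}\qquad\text{and}\qquad\frac{2\|\ell\|^4}{s(s+1)}.$$
Averaging (3.3), we obtain
$$\sum_Pe(P)\|\ell_P\|^4=\frac{s(s+1)}2,\qquad\sum_Pe(P)\|\ell_P\|^2\ge ds.$$
By the Cauchy–Schwarz inequality,
$$d^2s^2\le\Bigl(\sum_Pe(P)\Bigr)\Bigl(\sum_Pe(P)\|\ell_P\|^4\Bigr)=e_\zeta(B)\,\frac{s(s+1)}2 .$$
This is the statement. ∎

### 3.4. A preliminary bound

The next estimate will absorb a lower order term in §4.

**Lemma 3.3.** *One has $\frac12s(s+1)\le r$. Consequently, $s\le d-1$.*

*Proof.* A Hermitian form on $\operatorname{Sym}^2V$ is determined by its values on the squares $v^2$, $v\in V$. Hence, the first identity in (3.3) expresses a positive definite form on $\operatorname{Sym}^2V$ as a sum of $r$ forms of rank at most one. This gives the first inequality. The second one follows from (2.2). ∎

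## 4. The upper bound on the weight

We now return to the smooth covering $X'$ and use the Milnor fibers contained in it.

### 4.1. The signature inequality

For a resonant point $P$, let $m(P)$ be the number of its exponents $j$ with $j\ge h/n$.

**Proposition 4.1.** *One has*
$$\sum_Pm(P)\ \le\ \frac{(d-1)(d-2)}2+\Bigl(\frac14-\frac1{n^2}\Bigr)d^2+s.$$

*Proof.* By Theorem 2.1 and Poincaré duality, the $\zeta$-part of $H_*(X')$ is concentrated in degree two. Its dimension is therefore
$$\chi(\mathbb P^2\smallsetminus B')=d^2-3d+3.$$
By Rokhlin's formula [R], the nondegenerate intersection form on it has signature
$$\sigma(\mathbb P^2)-2\alpha(1-\alpha)[B']^2=1-2\alpha(1-\alpha)d^2.$$
Hence, its negative inertia index is
$$b^-=\tfrac12(d-1)(d-2)+\alpha(1-\alpha)d^2,$$
and $\alpha(1-\alpha)=\frac14-\frac1{n^2}$.

Put $M=\bigsqcup M_P$. By Lemma 2.3, the space $H_2(M)_\zeta$ has a negative semidefinite subspace $K$ of dimension $\sum m(P)$. The kernel of $H_2(M)\to H_2(X')$ is a quotient of
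$$H_3(X',M)\cong H_3(W,\partial W)\cong H^1(W),$$
so its $\zeta$-part has dimension at most $s$.

Thus, the image of $K$ in $H_2(X')_\zeta$ is a negative semidefinite subspace of dimension at least $\sum m(P)-s$. It intersects a maximal positive definite subspace trivially, so its dimension is at most $b^-$. ∎

### 4.2. The local inequality

**Lemma 4.2.** *For each simple resonant point $P$, one has*
$$e(P)\le\frac{2n}{n-1}\,m(P).$$

*Proof.* Let $j_0=h/n$. It is an exponent dividing $h$, and $j_0\le h/3$. The right hand side of the inequality equals $2h\,m(P)/(h-j_0)$. We go through Table 1.

– For $\mathbf A_k$, one has $m(P)=h-j_0$ and $e(P)=2h$, so equality holds.

– For $\mathbf D_k$, the number $j_0$ is odd and $m(P)=\frac12(h-j_0+3)$. The right hand side is then greater than $h+3$, whereas
$$e(P)=h+\frac{2(k-1)}{k-2}\le h+3.$$

– For $\mathbf E_6$, $\mathbf E_7$, $\mathbf E_8$ with $j_0=1$, one has $m(P)=6,7,8$, respectively, and $e(P)\le2m(P)$.

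– The only remaining case is $\mathbf E_6$ with $j_0=4$. Here $n=3$ and $m(P)=5$, and the inequality reads $12\le15$. ∎

### 4.3. Proof of Theorem 1.1

The case $\zeta=-1$ was settled in 2.4. For $n\ge3$, Proposition 4.1 and Lemma 3.3 give
$$\sum_Pm(P)\le\Bigl(\frac34-\frac1{n^2}\Bigr)d^2-\frac d2<\frac{3n^2-4}{4n^2}\,d^2 .$$
Combining this with Theorem 1.4 and Lemma 4.2, we obtain
$$\frac{2s}{s+1}\,d^2\le e_\zeta(B)<\frac{3n^2-4}{2n(n-1)}\,d^2.$$
The degree cancels, and
$$\frac1{s+1}>1-\frac{3n^2-4}{4n(n-1)}=\frac{(n-2)^2}{4n(n-1)}. \qquad ∎$$

## 5. Applications

### 5.1. Proof of Theorem 1.2

The upper bound is Theorem 1.1. For the lower bound, we use the curves studied by Hirano [H] and Cogolludo [C]:
$$B_n:\quad x^{2n}+y^{2n}+z^{2n}-2(x^ny^n+y^nz^n+z^nx^n)=0 .$$
This curve is the pull-back, under $(x:y:z)\mapsto(x^n:y^n:z^n)$, of a nonsingular conic tangent to the three coordinate lines. It has degree $2n$, and its singularities are $3n$ points of type $\mathbf A_{n-1}$, lying over the points of tangency.

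For $\zeta$ as in (2.1), one has $\zeta^{2n}=1$. Each singular point is resonant, with $m(P)=n-1$. Proposition 4.1 gives
$$3n(n-1)\le(2n-1)(n-1)+(n^2-4)+s,$$
that is, $s\ge3$. By Galois invariance, this holds for every $\zeta$ such that $-\zeta$ has order $n$. ∎

Note that $e_\zeta(B_n)=6n^2=\frac32d^2$. Hence, for every $n\ge3$, the curve $B_n$ has $s=3$ and gives equality in Theorem 1.4.

### 5.2. Cuspidal curves

Let $\zeta$ be a primitive sixth root of unity, so that $n=3$. By Lemma 2.3 and Table 1, the resonant simple singularities are $\mathbf A_{3k-1}$ and $\mathbf E_6$. For both types, $e(P)=6w(P)$. This proves (1.1).

A node is not resonant for any $\zeta\ne1$, and an ordinary cusp is resonant for the primitive sixth roots only. Hence, Corollary 1.3 follows from Lemma 2.2 and Theorem 1.1. In addition, (1.1) gives the following statement.

**Corollary 5.1.** *Let $B$ be a symplectic curve of degree $d$ with $\kappa$ ordinary cusps, any number of nodes, and no other singularities. If $(t^2-t+1)^s$ divides $\Delta_B$, then*
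$$\kappa\ge\frac{s\,d^2}{3(s+1)}.$$
*In particular, the exponents $1,2,3$ require at least $d^2/6$, $2d^2/9$, $d^2/4$ cusps, respectively.* ∎

The three bounds are attained by Zariski's sextic with six cusps on a conic and by the sextics with eight and nine cusps studied in [D].

### 5.3. Factorizations of the full twist

A factorization of the full twist in the braid group $\mathbb B_d$ into conjugates of $\sigma_1,\sigma_1^2,\sigma_1^3$ is the braid monodromy of a Hurwitz curve with positive nodes and ordinary cusps [M], [AK]. Corollary 1.3 therefore has a purely algebraic consequence.

**Corollary 5.2.** *Consider such a factorization, and assume that its factors act transitively on the strands. Let*
$$\pi=\bigl\langle x_1,\dots,x_d\bigm| x_1\cdots x_d=1,\ \ \beta(x_j)=x_j\text{ for all $j$ and all factors }\beta\bigr\rangle .$$
*Then $\pi'/\pi''$ has rank at most $44$.*

*Proof.* By van Kampen's theorem, $\pi$ is the group of the corresponding Hurwitz curve, which is irreducible by transitivity. Hence $\pi/\pi'=\mathbb Z_d$ and $\pi'=\pi_1(U)$. The invariant part of $H^1(U)$ is $H^1(\pi)=0$, so the rank of $\pi'/\pi''$ equals $2s\le44$. ∎

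More generally, Theorem 1.1 restricts the singularities in Kulikov's realization theorem [Ku]. A symplectic curve whose Alexander polynomial has a root $\zeta\ne1$ of multiplicity greater than $22$ must have a non-simple singular point with monodromy eigenvalue $\zeta$.
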